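\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb Z_{\ge 0}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\overline{M(1)}}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Singlet vertex algebras of arbitrary rank]{Classification of irreducible modules of singlet vertex algebras of arbitrary rank}
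\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M(1)$ be the vertex algebra of $\ell$ free bosons. Every simple Lie algebra of rank $\ell$ defines a family of subalgebras of $M(1)$, the singlet algebras. For $\ell=1$ these are the $\W(2,2p-1)$--algebras. We classify their irreducible modules in all types and for all $p\ge2$, and we determine the spectrum of Zhu's algebra. We also prove that the associated Feigin--Tipunin algebras are simple, $C_2$--cofinite and irrational, and we classify their irreducible modules.
\end{abstract}

\maketitle

\section{Introduction}

Let $M(1)$ be a free boson vertex algebra. Its Fock modules restrict to modules for any subalgebra, and one may ask whether all irreducible modules of the subalgebra are subquotients of them. For the singlet algebra $\W(2,2p-1)$, the kernel of a screening operator on one boson, this was proved by Wang \cite{W} for $p=2$ and by Adamovi\'c \cite{A} for all $p\ge2$. Later work treated the triplet algebras \cite{AM1}, the central charges of the minimal models \cite{AM2}, \cite{TW}, and Whittaker modules \cite{T}. All these results concern rank one.

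The construction makes sense for every simple Lie algebra $\g$. Let $L$ be its root lattice and $\h=\C\otimes L$. Scale the invariant form so that
\[ p_\alpha=(\alpha,\alpha)/2 \quad\text{is an integer $\ge2$ for every root $\alpha$.}\]
Let $V$ be the common kernel of the short screening operators on the lattice vertex algebra $V_L$, and put $\M=V\cap M(1)$. For simply laced $\g$ and $p_\alpha=p$, these are the Feigin--Tipunin algebra $W(p)_Q$ of \cite{FT} and the higher rank singlet algebra $W^0(p)_Q$.

Characters of their expected irreducible modules were studied in \cite{FT}, \cite{CM}. Adamovi\'c and Milas conjectured that $W(p)_Q$ is $C_2$--cofinite and irrational \cite[Conjecture 3.2(1)]{AM3}. Sugimoto \cite{S1}, \cite{S2} constructed the action of $\g$ on $W(p)_Q$ predicted in \cite{FT}. For $p\ge h^\vee-1$ he proved that $W(p)_Q$ is simple and that the invariants form the principal $\W$--algebra, and he constructed a family of irreducible modules. This theory is extended to other types in \cite{LS}, and the case $\g=\mathfrak{sl}_3$, $p=2$ is studied in \cite{AMW}. As far as we know, the classification of irreducible modules and the $C_2$--cofiniteness have remained open for general $\g$.

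In this paper we settle both problems, for all $\g$ and all $p_\alpha\ge2$. Label the Fock modules $F_x$ by $x\in\h$ as in Section \ref{s2}. Let $\LL(x)$ be the irreducible quotient of the $\M$--submodule generated by the highest weight vector of $F_x$. Our main result, Theorem \ref{main}, says that \emph{every irreducible $\N$--graded $\M$--module is isomorphic to some $\LL(x)$, and $\LL(x)\cong\LL(x')$ if and only if $x\sim x'$}. Here $\sim$ is the equivalence relation generated by
\begin{equation}\label{equiv}
x\sim s_\alpha x\qquad\text{whenever $\alpha$ is a root and }(x,\alpha)\in\{1,\dots,p_\alpha-1\}.
\end{equation}
So the rational curve of \cite{A} is replaced by the space $\h$ glued to itself along finitely many hyperplanes. We also prove that \emph{$V$ is simple, $C_2$--cofinite and irrational, and has exactly $|L^*/L|$ irreducible modules} (Theorems \ref{simple}, \ref{c2} and \ref{triplet}).

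We do not compute relations in Zhu's algebra. The adjoint group $G$ acts on $V$, and $V^G$ is a principal $\W$--algebra, whose highest weight modules are controlled by Fock modules. Hence the $G$--invariant correlation functions of an arbitrary irreducible $\M$--module are free field correlation functions. We show that their monodromy is given by a semisimple element $t\in G$, and that they determine the action of all vectors fixed by the centralizer of $t$. The representation theory of this centralizer then finishes the classification.

Several ideas come from earlier work. The relation between monodromy and twisted modules is familiar from orbifold theory (cf.\ \cite{Mc}). Lemma \ref{tame} adapts an argument of Dong and Mason \cite{DM}. Constant term identities are a standard tool in rank one \cite{AM2}, \cite{TW}. The exponentials in the proof of Theorem \ref{c2} are related to the irregular connections of \cite{FL}. For finite groups, invariant correlation functions and auxiliary pairs of fields colliding to the vacuum are used in \cite{R}.

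\section{Lattice vertex algebras and screening operators}\label{s2}

This section fixes notation and collects the known results that we use. For background see \cite{DL}, \cite{FB}, \cite{LL}, \cite{Z}. We write $Y(a,z)=\sum a_nz^{-n-1}$ and $o(a)=a_{\wt a-1}$. For a graded module $X=\bigoplus_{j\ge0} X(j)$, the graded dual is $X'$. The sign $\doteq$ means equality up to a nonzero constant.

Let $\Phi$ be the root system of $\g$, with simple roots $\alpha_1,\dots,\alpha_\ell$, Weyl group $W$ and weight lattice $P$. Put $p_i=p_{\alpha_i}$ and $\alpha^\vee=\alpha/p_\alpha$. The lattice $L$ is even, and $L\subset P\subset L^*$. Let $G$ be the adjoint group, with maximal torus $T=\Hom(L,\C^\times)$. The irreducible module of highest weight $\lambda$ is denoted by $E_\lambda$.

Let $M(1)$ be the free boson algebra of $\h$. Define $x_0\in\h$ by $(x_0,\alpha_i)=p_i-1$, and take the Virasoro element $\omega=(\frac12\sum_j h_j(-1)^2+x_0(-2))\one$, where $\{h_j\}$ is an orthonormal basis. Put $F_x=M(1,x_0-x)$. We identify all $F_x$ as vector spaces. The highest weight vector $v_x$ has conformal weight
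\[ \Delta(x)=\tfrac12\big((x,x)-(x_0,x_0)\big).\]
Thus $e^{-\nu}=v_{x_0+\nu}$ and $V_L=\bigoplus_{\nu\in L}F_{x_0+\nu}$.

A homogeneous $a\in F_{x_0+\nu}$ defines a vertex operator from $F_x$ to $F_{x+\nu}$, and
\[ Y(a,z)v_x=z^{\Delta(x+\nu)-\Delta(x)-\wt a}\big(\tau_a(x)v_{x+\nu}+O(z)\big)\]
for a polynomial $\tau_a$. For $a\in M(1)$ we write $o(a)v_x=\psi_x(a)v_x$.

Throughout, $y=z-1$ and $y_i=z_i-1$. Let $a^i\in F_{x_0+\nu_i}$ be homogeneous with $\nu_i\in L$, let $b\in F_{x_0-\sum\nu_i}$, and let $f\in F_x'$. Wick's theorem gives
\begin{equation}\label{wick}
\big\la f,Y\big(Y(a^1,y_1)\cdots Y(a^n,y_n)b,1\big)v_x\big\ra
=R\prod_i z_i^{\Delta(x+\nu_i)-\Delta(x)-\wt a^i},
\end{equation}
where $R$ is a polynomial in $x$, $z_i$, $y_i^{-1}$, $(y_i-y_j)^{-1}$. If $v_x$ is replaced by another vector of $F_x$, then $R$ may also involve $z_i^{-1}$. Similarly, let $\nu\in P$ and let $a\in F_{x_0+\nu}$, $b\in F_{x_0-\nu}$ be homogeneous. After analytic continuation towards $z=0$,
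\begin{equation}\label{lead}
\psi_x(Y(a,y)b)\doteq z^{\Delta(x+\nu)-\Delta(x)-\wt a}\big(\tau_a(x)\tau_b(x+\nu)+O(z)\big),
\end{equation}
and the last factor is holomorphic at $0$.

The screening operators are $Q_i=e^{\alpha_i}_0$ and $\tQ_i=e^{-\alpha_i^\vee}_0$. On $F_{x_0+\nu}$, $\nu\in P$, we have $Q_i\tQ_j\doteq\tQ_jQ_i$. Indeed, the operator product is regular for $i\ne j$, and for $i=j$ its residue is a total derivative \cite[Lemma 2.1]{A}. Define
\[ V_\nu=\bigcap_i\Ker_{F_{x_0+\nu}}\tQ_i\quad(\nu\in P),\qquad V=\bigoplus_{\nu\in L}V_\nu,\qquad \M=V_0 .\]
The $\tQ_i$ are derivations up to cocycle factors. So for $a\in V_\nu$ and $b\in V_{\nu'}$, the coefficients of $Y(a,z)b$ lie in $V_{\nu+\nu'}$.

We need the structure of Feigin--Fuchs modules in the following form (see \cite{FF}, \cite{AM1}, \cite{NT}, and the summary in \cite[Section 3]{CNS}).

\begin{theorem}\label{rank1}
Let $\ell=1$, and write $F(s)$ for $F_x$ with $(x,\alpha)=s$.
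\begin{enumerate}
\item[(i)] For $0\le r<p$ and $n\ge0$, the kernel $Z_{r,n}$ of $Q^{n+1}$ on $F(r+pn)$ is an irreducible Virasoro module, generated by the highest weight vector. The operator $Q^n$ is injective on $Z_{r,n}$.
\item[(ii)] The kernel of $\tQ$ on $\bigoplus_{n\in\Z}F(p-1+pn)$ is $\bigoplus_{n\ge0}\bigoplus_{k=0}^nQ^kZ_{p-1,n}$.
\end{enumerate}
\end{theorem}

In higher rank we apply this through the splitting $\h=\C\alpha_i\oplus\alpha_i^\perp$. The operators $Q_i$ and $\tQ_i$ act only on the first tensor factor of a Fock module.

Let $\kappa=1/p_\theta$, where $\theta$ is a long root. Let $\W\subset M(1)$ be the Miura image of the universal principal $\W$--algebra of $\g$ at level $\kappa-h^\vee$. This makes sense for any $\kappa\neq0$ after rescaling the form. We use two known facts.

\begin{enumerate}
\item[(W1)] $\W$ is killed by all $Q_i$ and $\tQ_i$. It is freely generated by homogeneous vectors $w^j=P_j(h(-1))\one+(\text{terms with fewer oscillators})$, where $P_1,\dots,P_\ell$ are basic $W$--invariant polynomials. See \cite[Chapter 15]{FB}, \cite{Ar3}.
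\item[(W2)] For dominant $\lambda\in P$, let $D^\kappa_\lambda$ be the Drinfeld--Sokolov reduction of the Weyl module. The $D^\kappa_\lambda$ are specializations of a free $\C[\kappa]$--module, and they are irreducible for irrational $\kappa$. The reduction of the Wakimoto module of highest weight $\lambda$ is $F_{x_0+\lambda}$ \cite[Sections 2 and 3]{AF}. For every $\kappa$, $D^\kappa_\lambda/C_2(D^\kappa_\lambda)$ is finitely generated over $\W/C_2(\W)$ (\cite{Ar1}, \cite[Section 7]{Ar2}).
\end{enumerate}

\begin{lemma}\label{walg}
\begin{enumerate}
\item[(i)] The inclusion $\W\subset M(1)$ gives $\W/C_2(\W)\cong\C[\h]^W$, and $[w]\mapsto(x\mapsto\psi_x(w))$ is an isomorphism $A(\W)\cong\C[\h]^W$.
\item[(ii)] Some $F_x$ is an irreducible $\W$--module.
\item[(iii)] Let $N$ be an $\N$--graded $\W$--module, $u'\in N'$, and let $u\in N(0)$ satisfy $o(w)u=\psi_x(w)u$ for all $w\in\W$. Then there are $\eta\in\h$ and $f\in F_x'[\varepsilon^{-1}]$ such that
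\[ \la u',Y(w,1)u\ra=\Res_{\varepsilon}\la f,Y(w,1)v_{x+\varepsilon\eta}\ra\qquad(w\in\W).\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{rank1}(i), $\W$ lies in the tensor product of the Virasoro algebra of $\alpha_i$ with the bosons of $\alpha_i^\perp$. So $\psi_x(w)$ is $s_i$--invariant in $x$. The leading term of $\psi_x(w^j)$ is $\pm P_j(x)$, and (i) follows.

For $n\ne0$, the mode of $w^j$ lowering the degree by $n$ acts on $F_x$ as a polynomial in $x$ with leading term $\pm(\nabla P_j(x))(n)$. The gradients form a basis of $\h$ for regular $x$. So for each $d$ and for $x$ outside a hypersurface, the ordered monomials $w_I$ of degree $d$ in the raising modes give a basis $\{w_Iv_x\}$ of $F_x(d)$. The same holds for the lowering modes and $F_x'$. This proves (ii).

For (iii), let $u'$ have degree $d$. The degree $d$ component of $Y(w,1)u$ is $\sum_IP_I(w;x)w_Iu$, with coefficients polynomial in $x$ that do not depend on $N$. Taking $N$ to be a Fock module, we express $P_I(w;x)$ through the matrix coefficients of $Y(w,1)v_x$, with coefficients rational in $x$ and independent of $w$. Restrict to a generic line $x+\varepsilon\eta$ and take the constant term.
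\end{proof}

A \emph{diagonal coefficient} of a module $X$ is a functional $a\mapsto\la u',o(a)u\ra$ with $u\in X$, $u'\in X'$ homogeneous and $\la u',u\ra=1$. All group actions below are rational and fix $\omega$.

\begin{lemma}\label{tools}
Let $B$ be a vertex operator algebra with an action of a reductive group $K$, and let $X$, $X_i$ be irreducible ordinary $B$--modules.
\begin{enumerate}
\item[(i)] Let $X_1,\dots,X_r$ be pairwise non-isomorphic. Any linear maps from finite-dimensional subspaces of $X_i$ to $X_i$ are realized simultaneously by a linear combination of modes of $B$.
\item[(ii)] If $B$ is simple, the map $B\otimes X\to X((z))$, $a\otimes u\mapsto Y(a,z)u$, is injective.
\item[(iii)] If $K$ acts compatibly on $X$, then the nonzero multiplicity spaces of $X$ are irreducible, pairwise non-isomorphic $B^K$--modules.
\item[(iv)] Suppose that $X_1$ and $X_2$ have finitely many $K$--conjugates up to isomorphism, and that they have diagonal coefficients which agree on $B^K$. Then they are $K$--conjugate.
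\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Jacobson's density theorem combined with \cite[Section 4.5]{LL}. Part (ii) is \cite[Lemma 3.1]{DM}. Part (iii) follows from (i) by averaging over $K$; see \cite{DLM1}, \cite{KR}.

Suppose (iv) fails. By (i), there is $a\in B$ such that $o(a)$ is $1$ on the relevant graded piece of every conjugate of $X_1$, and $0$ on that of every conjugate of $X_2$. Such $a$ form a $K$--stable affine space, so one of them lies in $B^K$. The two coefficients take the values $1$ and $0$ on it, a contradiction.
\end{proof}

\section{The vertex operator algebras $\M$ and $V$}\label{s3}

The group action in the next theorem is that of \cite{FT}, \cite{S1}, \cite{LS}. We include a short proof that covers our setting.

\begin{theorem}\label{action}
The space $\bigoplus_{\nu\in P}V_\nu$ is a $\g$--module with weight spaces $V_\nu$, in which $f_i$ acts as $Q_i$. The group $G$ acts on $V$ by automorphisms, and
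\[ V^T=\M,\qquad V^G=\W.\]
\end{theorem}

\begin{proof}
By Theorem \ref{rank1}, $\Ker\tQ_i$ is an integrable $\mathfrak{sl}_2$--module with $f_i=Q_i$. Let $a\in V_\nu$ and $m=(\nu,\alpha_i^\vee)$. Write $a=\sum_kQ_i^ka^k$, where $a^k$ is a highest weight vector of weight $m+2k\ge k$.

For $j\ne i$ put $r=p_i-1+(\alpha_j^\vee,\alpha_i)$. The last summand is $0$, $-1$ or $-p_i/p_j$, so $0\le r<p_i$. The vector $\tQ_ja^k$ is killed by $Q_i^{m+2k+1}$, so its first tensor factors lie in $Z_{r,m+2k}$. These Virasoro modules are pairwise non-isomorphic, and $Q_i^k$ is injective on $Z_{r,m+2k}$. Hence $\tQ_ja=0$ forces $\tQ_ja^k=0$ for all $k$. So $\bigoplus V_\nu$ is stable under $e_i$.

Let $j\ne i$ and $n=-(\alpha_j,\alpha_i^\vee)$. The operator $f_j$ has weight $n$ for the $i$th copy of $\mathfrak{sl}_2$, and $(\operatorname{ad}f_i)^{n+1}f_j=(Q_i^{n+1}e^{\alpha_j})_0=0$. The eigenspaces of $L(0)$ are finite-dimensional, so $[e_i,f_j]=0$, and the Serre relations follow. A map between integrable $\g$--modules which commutes with a Borel subalgebra commutes with $\g$. Applying this to the products $V\otimes V\to V$ shows that $G$ acts by automorphisms.

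By (W1), $\W\subset V^G$. For the converse, view $M(1)$ as the ring of functions on the jet space $J\h$, graded by the number of oscillators. By Theorem \ref{rank1}(i), the top component $s$ of a vector in $V^G$ is a function on $J(\h/s_i)$ for each $i$. So $s$ is $W$--invariant, and it is a regular function on $J(\h/W)$ away from the discriminant. The map $\h/s_i\to\h/W$ is \'etale at the generic point of the $i$th wall, and jets commute with \'etale base change. Hence $s$ has no pole along the discriminant. Thus $s$ is the top component of a vector in $\W$, and induction on the degree gives $V^G=\W$.
\end{proof}

For dominant $\lambda\in P$, the vector $e^{-\lambda}$ lies in $V_\lambda$ and is killed by $Q_i^{(\lambda,\alpha_i^\vee)+1}$. So it generates a copy of $E_\lambda$. For $\nu\in W\lambda$, let $a(\nu)\in V_\nu$ be an extremal vector of this copy. Put
\[ d_\alpha(\nu,x)=\prod_{0<j<(\nu,\alpha),\ p_\alpha\nmid j}\big((x,\alpha)+j\big),\qquad c_\nu(x)=\prod_{\alpha\in\Phi}d_\alpha(\nu,x).\]

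\begin{proposition}\label{product}
For every $\nu\in P$ we have $\tau_{a(\nu)}(x)\,\tau_{a(-\nu)}(x+\nu)\doteq c_\nu(x)$.
\end{proposition}

\begin{proof}
Since $d_{-\alpha}(-\nu,x+\nu)=\pm d_\alpha(\nu,x)$, it is enough to show that
\begin{equation}\label{tau}
\tau_{a(\nu)}(x)\doteq\prod_{\alpha<0}d_\alpha(\nu,x).
\end{equation}
This is clear for dominant $\nu$. Assume it for $\nu$, and let $n=(\nu,\alpha_i^\vee)>0$. Then $a(s_i\nu)\doteq Q_i^na(\nu)$ and $Q_i^{n+1}a(\nu)=0$.

We first work in rank one, with $e=e^{-n\alpha/2}$ and $s=(x,\alpha)$. Then
\[ \tau_{Q^ne}(x)\doteq\Res_{y_1,\dots,y_n}\prod_{k<l}(y_k-y_l)^{2p}\prod_ky_k^{-pn}(1+y_k)^{p-1-s}.\]
Morris' identity \cite{Mo} states that for $A,B\in\N$ the constant term of
\[ \prod_k(1-y_k)^A(1-y_k^{-1})^B\prod_{k\ne l}(1-y_k/y_l)^p\]
equals
\[ \prod_{j=0}^{n-1}\frac{(A+B+jp)!\,((j+1)p)!}{(A+jp)!\,(B+jp)!\,p!}.\]
Take $A=-s$ and $B=p-1$. As both sides are polynomial in $s$, we obtain $\tau_{Q^ne}(x)\doteq\prod_{0<j<pn,\ p\nmid j}(j-s)$.

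Passing from a primary vector to a given Virasoro descendant multiplies $\tau$ by a universal polynomial in the three conformal weights involved. These weights are the same for $Q^ne$ at $x$ as for $e$ at $-x$. By Theorem \ref{rank1}(i), the first tensor factors of $a(\nu)$ are descendants of $e$. Therefore
\[ \tau_{a(s_i\nu)}(x)\doteq d_{-\alpha_i}(s_i\nu,x)\,\tau_{a(\nu)}(s_ix).\]
Since $s_i$ permutes the negative roots other than $-\alpha_i$, this is \eqref{tau} for $s_i\nu$.
\end{proof}

\begin{theorem}\label{simple}
The vertex operator algebra $V$ is simple.
\end{theorem}

\begin{proof}
A highest weight vector of weight $\lambda\ne0$ has conformal weight at least $\Delta(x_0+\lambda)>0$. So $V$ is $\N$--graded with $V(0)=\C\one$. It therefore has a largest proper ideal $I$, which is $G$--stable.

Let $\lambda\in L$ be dominant. Since $c_\lambda(x_0)\ne0$, some mode of $a(-\lambda)$ sends $e^{-\lambda}$ to a nonzero multiple of $\one$. So $e^{-\lambda}\notin I$, and $\psi_{x_0+\lambda}$ vanishes on $I_0=I\cap\M$. These points are Zariski dense, so all $\psi_x$ vanish on $I_0$.

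Suppose $I\ne0$. Then $I_0\ne0$, because every irreducible $G$--module has the weight zero. Take $x$ as in Lemma \ref{walg}(ii). The vectors $m_nv_x$, $m\in I_0$, span a $\W$--submodule of $F_x$, which is nonzero by Lemma \ref{tools}(ii) for $M(1)$. Hence $v_x=o(m)v_x$ for some $m\in I_0$, a contradiction.
\end{proof}

By Lemma \ref{tools}(iii), the $V_\nu$, $\nu\in L$, are irreducible and pairwise non-isomorphic $\M$--modules. Likewise
\[ V=\bigoplus_{\lambda\in L\ \mathrm{dominant}}E_\lambda\otimes\W_\lambda,\]
where the $\W_\lambda=\Hom_G(E_\lambda,V)$ are irreducible and pairwise non-isomorphic $\W$--modules. The module $\W_\lambda$ is generated by $e^{-\lambda}$.

Let $E$ be an irreducible $G$--module with a weight basis $\{v_i\}$ and dual basis $\{v_i^*\}$. For $a\in\Hom_G(E,V)$ and $b\in\Hom_G(E^*,V)$ put
\begin{equation}\label{theta}
\Theta(g,z)=\sum_iY(a(gv_i),z)\,b(v_i^*)\qquad(g\in G).
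\end{equation}
The coefficients are regular maps $G\to V$, equivariant for conjugation on $G$. At $g=1$ they take values in $\W$.

\begin{lemma}\label{galois}
\begin{enumerate}
\item[(i)] For irreducible $G$--modules $E$, $E'$, the space $\Hom_G(E\otimes E',V)$ is spanned by the maps $v\otimes v'\mapsto a(v)_nb(v')$, where $a\in\Hom_G(E,V)$ and $b\in\Hom_G(E',V)$.
\item[(ii)] The coefficients of the series \eqref{theta} span the space of equivariant regular maps $G\to V$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the commutator formula, the span in (i) is a $\W$--submodule. So it has the form $\bigoplus S_\lambda\otimes\W_\lambda$ with $S_\lambda\subset\Hom_G(E\otimes E',E_\lambda)$. If some $S_\lambda$ were proper, all our maps would kill a common nonzero tensor, contrary to Lemma \ref{tools}(ii). Part (ii) follows from (i) and the Peter--Weyl theorem.
\end{proof}

\section{Spanning sets and $C_2$--cofiniteness}\label{s4}

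In this section we show that $V$ and $\M$ are finite over $\W$ modulo $C_2$. For a $\W$--module $N$, let $C_1(N)$ be the span of the vectors $w_{-1}u$ with $\wt w>0$.

\begin{lemma}\label{c1}
The space $\W_\lambda/C_1(\W_\lambda)$ is finite-dimensional.
\end{lemma}

\begin{proof}
The canonical map from the Weyl module to the Wakimoto module is defined over $\C[\kappa]$. By (W2) it induces maps $D^\kappa_\lambda\to F_{x_0+\lambda}$, continuous in $\kappa$, whose images contain $e^{-\lambda}$. For irrational $\kappa$ the image is generated by $e^{-\lambda}$, so it is killed by every $\tQ_i$. These operators are defined on $F_{x_0+\lambda}$ for all $\kappa\neq0$ and are continuous in $\kappa$. So at our value of $\kappa$ the image lies in $V_\lambda$. Since $V_\lambda$ is completely reducible over $\W$, the module $\W_\lambda$ is a quotient of $D^\kappa_\lambda$. Now use the last assertion of (W2).
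\end{proof}

\begin{theorem}\label{finite}
Let $K\subset G$ be a reductive subgroup and $B=V^K$.
\begin{enumerate}
\item[(i)] $B/C_2(B)$ is a finitely generated $\W/C_2(\W)$--module. In particular, $B$ is strongly finitely generated, and $A(B)$ is finitely generated as a left and as a right $A(\W)$--module.
\item[(ii)] Every irreducible $\N$--graded $B$--module is ordinary. Only finitely many of them have a given character of $A(\W)$ in their top level.
\end{enumerate}
\end{theorem}

\begin{proof}
The algebra $\bigoplus_\lambda E_\lambda$ with the Cartan product is finitely generated, and hence so is its algebra of $K$--invariants. Choose finitely many generators $v_s\in E_{\lambda_s}^K$ with $\lambda_s\ne0$. By Lemma \ref{c1} there is $d$ such that all vectors of weight $>d$ in $\W_{\lambda_s}$ lie in $C_1(\W_{\lambda_s})$.

By repeated use of Lemma \ref{galois}(i), $E_\lambda^K\otimes\W_\lambda$ lies in the span of the vectors
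\begin{equation}\label{mono}
a^1_{n_1}\cdots a^k_{n_k}\one,\qquad a^i\in v_{s_i}\otimes\W_{\lambda_{s_i}},\quad \lambda_{s_1}+\dots+\lambda_{s_k}=\lambda.
\end{equation}
Here $k$ is at most the height of $\lambda$.

Modulo $C_1(B)$ we may assume that $\wt a^i\le d$ for all $i$. Indeed, if $a^i=w_{-1}a$, write
\[ a^i_n=\sum_{j<0}w_ja_{n-j-1}+\sum_{j\ge0}a_{n-j-1}w_j .\]
Move $w_j$ to the left end if $j<0$, and to the right end if $j\ge0$. The resulting terms lie in $C_1(B)$ or vanish. Every commutator that appears gives vectors \eqref{mono} with smaller $\sum\wt a^i$, so induction applies.

A vector \eqref{mono} whose weight exceeds $\sum\wt a^i$ lies in the first step of Li's filtration, which is $C_2(B)$ \cite{Li}. The lowest weight $\Delta(x_0+\lambda)$ of $\W_\lambda$ grows quadratically in $\lambda$, while $kd$ grows linearly. So $E_\lambda^K\otimes\W_\lambda\subset C_1(B)+C_2(B)$ for all but finitely many $\lambda$. By Lemma \ref{c1}, $C_1(B)+C_2(B)$ has finite codimension, and induction on the weight gives the first assertion of (i). The others follow, since $\operatorname{gr}A(B)$ is a quotient of $B/C_2(B)$.

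The finitely generated algebra $A(B)$ is a finite module over a commutative subalgebra. So it satisfies a polynomial identity, and its simple modules are finite-dimensional. Together with strong finite generation, this shows that irreducible $\N$--graded modules are ordinary. A simple $A(B)$--module containing a character $\chi$ of $A(\W)$ is a quotient of the finite-dimensional module $A(B)\otimes_{A(\W)}\chi$. This proves (ii).
\end{proof}

\begin{theorem}\label{c2}
The vertex operator algebra $V$ is $C_2$--cofinite.
\end{theorem}

\begin{proof}
For $\xi\in\h$, let $\varphi_\xi:M(1)\to\C$ be the evaluation $h(-1)\mapsto(h,\xi)$, $h(-n)\mapsto0$ for $n\ge2$. Let $\chi$ be a character of the algebra $V/C_2(V)$. By Lemma \ref{walg}(i), $\chi=\varphi_\xi$ on $\W$ for some $\xi$. By Theorem \ref{finite} it suffices to prove that $\xi=0$.

For $a\in V_\nu$ and $b\in V_{-\nu}$, the formula for lattice vertex operators shows that $\varphi_\xi(Y(a,z)b)\in e^{-(\nu,\xi)z}\C[z^{\pm1}]$. So each series \eqref{theta} satisfies
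\[ \varphi_\xi(\Theta(t,z))=\sum_\nu \nu(t)\,e^{-(\nu,\xi)z}q_\nu(z)\qquad(t\in T)\]
with finitely many Laurent polynomials $q_\nu$. At $t=1$ this equals $\chi(\Theta(1,z))$, which lies in $\C[z^{-1}]$ because $\chi$ kills $C_2(V)$. Hence $\sum_{(\nu,\xi)=c}q_\nu=0$ for every $c\ne0$.

Define $t(s)\in T$ by $\nu(t(s))=e^{s(\nu,\xi)}$. We have shown that $\varphi_\xi(\Theta(t(s),z))$ is independent of $s$. By Lemma \ref{galois}(ii), the same holds with $\Theta$ replaced by the map $g\mapsto\operatorname{tr}_\g(g)\one$. Thus $\sum_{\alpha\in\Phi}e^{s(\alpha,\xi)}$ is constant, and $\xi=0$.
\end{proof}

\section{Representations of $\M$ and their monodromy}\label{s5}

Let $N$ be an irreducible $\N$--graded $\M$--module. It is ordinary by Theorem \ref{finite}. In this section we attach to $N$ an element $t\in T$, and we embed $N$ in a module for a larger subalgebra of $V$.

Functionals on $\M$ are extended to $V$ by zero on $V_\nu$, $\nu\ne0$. The \emph{correlation functions} of a functional $\psi$ are
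\[ \psi[a^1,\dots,a^n;b]=\psi\big(Y(a^1,y_1)\cdots Y(a^n,y_n)b\big)\qquad(a^i,b\in V).\]
By locality they lie in the localization of $\C[[y_1,\dots,y_n]]$ at the $y_i$ and $y_i-y_j$, and they are symmetric in the pairs $(a^i,y_i)$. Let $\E_n$ be the subalgebra generated by $z_i^c$ $(c\in\C)$, $\log z_i$, $y_i^{-1}$ and $(y_i-y_j)^{-1}$. Let $\sigma_i$ be its automorphism
\[ z_i^c\mapsto e^{2\pi\sqrt{-1}c}z_i^c,\qquad \log z_i\mapsto\log z_i+2\pi\sqrt{-1},\]
which fixes the other generators. For $n=1$ we write $\sigma$. Its invariants are $\C[z^{\pm1},y^{-1}]$.

\begin{definition}
A functional $\psi$ on $\M$ has \emph{monodromy} $t\in T$ if, for all $\nu\in L$, $a\in V_\nu$ and $b\in V_{-\nu}$,
\[ \psi[a;b]\in\E_1\quad\text{and}\quad\sigma\psi[a;b]=\nu(t)\psi[a;b].\]
A module has monodromy $t$ if all its matrix coefficients $\psi_{u',u}(a)=\la u',Y(a,1)u\ra$ do.
\end{definition}

By \eqref{wick}, the subquotients of $F_x$ have monodromy $t_x$, where $\nu(t_x)=e^{2\pi\sqrt{-1}(\nu,x)}$.

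Let $m\in\M$ and $f\in\C[\zeta^{\pm1},(\zeta-1)^{-1}]$. Write $m_f^0$ and $m_f^\infty$ for $\Res_\zeta f(\zeta)Y(m,\zeta)$ with $f$ expanded at $0$ and at $\infty$, and put $m_f^1=\Res_yf(1+y)Y(m,y)$. The Jacobi identity gives
\begin{gather}
\psi_{u',u}(m^1_fv)=\psi_{u'm_f^\infty,\,u}(v)-\psi_{u',\,m_f^0u}(v),\label{ward}\\
[m_f^1,Y(a,y)]=\sum_{j\ge0}\frac{f^{(j)}(z)}{j!}\,Y(m_ja,y).\label{comm}
\end{gather}
Fix a common eigenvector $u_0\in N(0)$ of $A(\W)$. By Lemma \ref{walg}(i), its eigenvalue is $\psi_x$ for some $x$.

\begin{lemma}\label{tame}
All correlation functions of matrix coefficients of $N$ lie in the algebras $\E_n$. Moreover, for homogeneous $a\in V$, any $b\in V$ and any $u'\in N'$,
\begin{equation}\label{bound}
\psi_{u',u_0}[a;b]\in\sum_{\nu\in L}z^{\Delta(x+\nu)-\Delta(x)-\wt a}\,\C[y^{\pm1},\log z].
\end{equation}
\end{lemma}

\begin{proof}
Write $\mathcal Y(a^1\otimes\dots\otimes a^n)=Y(a^1,y_1)\cdots Y(a^n,y_n)$. Let $\xi_1,\dots,\xi_r$ be a weight basis of an irreducible $G$--submodule $E\subset V^{\otimes n}$, and let $b_1,\dots,b_r$ be the dual basis of a copy of $E^*$ in $V$. Put $\E=\E_n$. To prove \eqref{bound}, take instead $n=1$ and $E\subset V(\wt a)$, and let $\E$ be the right side of \eqref{bound}. In both cases $\E$ is a module over $\C[y_1^{\pm1},\dots,y_n^{\pm1}]$. Put
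\[ S=\Big\{(c_1,\dots,c_r)\in V^r:\ \psi_{u',u_0}\Big(\sum_j\mathcal Y(\xi_j)c_j\Big)\in\E\ \text{ for all }u'\in N'\Big\}.\]
The series $\sum_j\mathcal Y(\xi_j)b_j$ has coefficients in $V^G=\W$. So $(b_j)\in S$ by Lemma \ref{walg}(iii) and \eqref{wick}.

We claim that $S$ is an $\M$--submodule. Let $(c_j)\in S$, $m\in\M$ and $k\in\Z$. For large $d$, choose a Laurent polynomial $q$ with coefficients in $\C[y_1^{\pm1},\dots,y_n^{\pm1}]$ such that
\[ f(\zeta):=q(\zeta-1)\,\zeta^d\prod_i(\zeta-z_i)^d=(\zeta-1)^k+O\big((\zeta-1)^d\big).\]
Then $m_f^1c_j=m_kc_j$ and $m_f^0u_0=0$. By \eqref{comm}, $m_f^1$ commutes with every $\mathcal Y(\xi_j)$. So \eqref{ward} gives
\[ \psi_{u',u_0}\Big(\sum_j\mathcal Y(\xi_j)m_kc_j\Big)=\psi_{u'm_f^\infty,u_0}\Big(\sum_j\mathcal Y(\xi_j)c_j\Big).\]
Since $u'm_f^\infty\in N'[y_1^{\pm1},\dots,y_n^{\pm1}]$, this lies in $\E$, and the claim follows.

The $b_j$ are linearly independent weight vectors. By Lemma \ref{tools}(i), $S$ contains $(b,0,\dots,0)$ for every $b$ of the same $T$--weight as $b_1$, and similarly in the other positions. For $b$ of any other weight the correlation function vanishes. This proves both assertions for $u_0$. Finally, $u_0$ generates $N$, and \eqref{ward}, \eqref{comm} with $f=\zeta^k$ carry the first assertion from a vector $u$ to $m_ku$.
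\end{proof}

\begin{proposition}\label{monodromy}
The module $N$ has monodromy $t$ for some $t\in T$.
\end{proposition}

\begin{proof}
We use two injective Laurent expansions of functions in $\E_n$.
\begin{itemize}
\item The expansion in $y_i$ commutes with $\sigma_j$ for $j\ne i$. In a correlation function, its coefficients replace $a^i,b$ by $a^i_kb$.
\item The expansion in $z_i-z_j$, with $z_j$ kept as a variable, turns $\sigma_i\sigma_j$ into $\sigma_j$ and commutes with the other $\sigma_l$. Its coefficients replace $a^i,a^j$ by $a^i_ka^j$.
\end{itemize}
Let $\psi=\psi_{u',u}$. If $a^i\in\M$, then $\sigma_i$ fixes $\psi[a^1,\dots,a^n;b]$. Indeed, the first expansion reduces this to $n=1$, where the function is rational. By the second expansion, $\sigma_i\sigma_j$ fixes it whenever $a^i$ and $a^j$ have opposite $T$--weights.

Fix $\nu\in L$. Since $V$ is simple, the vectors $a_kb$ with $a\in V_\nu$, $b\in V_{-\nu}$ span $\M$, and there are $a^\pm\in V_{\pm\nu}$ and $l\in\Z$ with $a^+_la^-=\one$. For such $a,b$ put $\Gamma=\psi[a^+,a^-,a;b]$. It is fixed by $\sigma_1\sigma_2$ and by $\sigma_2\sigma_3$, so $\sigma_3\Gamma=\sigma_1\Gamma$.

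Take the coefficient of $(z_1-z_2)^{-l-1}$ in this equality, and then the coefficient of $y_3^{-k-1}$. On the left we get the coefficient of $y^{-k-1}$ in $\sigma\psi[a;b]$. On the right, performing the two expansions in the other order, we get a fixed coefficient of $\sigma_1\psi[a^+,a^-;a_kb]$. This depends only on $a_kb$, and linearly. So there is a functional $\psi^\sigma_{u',u}$ on $\M$ with
\[ \sigma\psi_{u',u}[a;b]=\psi^\sigma_{u',u}[a;b]\qquad(a\in V_\nu,\ b\in V_{-\nu}).\]

Apply $\sigma$ to \eqref{ward} with $v=Y(a,y)b$, and use \eqref{comm}. Since $\sigma$ fixes $f^{(j)}(z)$, the functionals $\psi^\sigma_{u',u}$ also satisfy \eqref{ward}. Taking $v=\one$ and $f=\zeta^k$, we see that $\psi^\sigma_{u',u}(\one)$ is an invariant pairing of $N'$ and $N$. By Schur's lemma it equals $\gamma(\nu)\la u',u\ra$ for a scalar $\gamma(\nu)$. Taking $v=\one$ and $f=(\zeta-1)^{-1}$, we get $\psi^\sigma_{u',u}=\gamma(\nu)\psi_{u',u}$.

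Finally, let $a^i\in V_{\nu_i}$. By the first expansion, $\sigma_i$ multiplies $\psi[a^1,a^2;b]$ by $\gamma(\nu_i)$. These functions are not all zero, as $V$ is simple. The second expansion now gives $\gamma(\nu_1+\nu_2)=\gamma(\nu_1)\gamma(\nu_2)$. So $\gamma\in\Hom(L,\C^\times)=T$.
\end{proof}

The next result lets us compare $N$ with Fock modules. Let $G_t$ be the centralizer of $t$ in $G$.

\begin{proposition}\label{compare}
Let $\psi$ be a functional with monodromy $t$ whose restriction to $\W$ is a character of $A(\W)$. Then there is $x\in\h$ with $t_x=t$ and $\psi=\psi_x$ on $\W$. For every such $x$ we have $\psi=\psi_x$ on $V^{G_t}$.
\end{proposition}

\begin{proof}
Choose $x$ with $\psi=\psi_x$ on $\W$. For each series \eqref{theta},
\[ \psi(\Theta(t,y))=\sigma\psi(\Theta(1,y))=\sigma\psi_x(\Theta(1,y))=\psi_x(\Theta(t_x,y)).\]
By Lemma \ref{galois}(ii), $\psi(\vartheta(t))=\psi_x(\vartheta(t_x))$ for every equivariant regular map $\vartheta:G\to V$. Taking for $\vartheta$ the class functions times $\one$, we find that $t\in Wt_x$. So after moving $x$ by $W$ we have $t_x=t$. The conjugacy class $G/G_t$ is closed in $G$, and $G$ is reductive. Hence every vector of $V^{G_t}$ has the form $\vartheta(t)$.
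\end{proof}

The Weyl group acts on $\M=V^T$. The functional $\psi_x\circ w^{-1}$ has monodromy $t_{wx}$ and agrees with $\psi_{wx}$ on $\W$. For generic $x$ the centralizer of $t_{wx}$ is $T$. By Proposition \ref{compare} and continuity,
\begin{equation}\label{weyl}
\psi_x\circ w^{-1}=\psi_{wx}\quad\text{on }\M\qquad(x\in\h,\ w\in W).
\end{equation}

For $t\in T$ put
\[ \Phi_t=\{\alpha\in\Phi:\alpha(t)=1\},\qquad U_t=\bigoplus_{\nu\in\Z\Phi_t}V_\nu .\]

\begin{proposition}\label{lift}
If $N$ has monodromy $t$, then there are an irreducible $\N$--graded $U_t$--module $X$, an integer $j$, and an embedding $N(0)\to X(j)$ which commutes with $o(m)$ for all $m\in\M$.
\end{proposition}

\begin{proof}
We use the algebra $A_n(U_t)=U_t/O_n$ of \cite{DLM2}. Here $O_n$ is spanned by the vectors $(L(-1)+L(0))a$ and
\[ a\circ_nb=\Res_y\frac{(1+y)^{\wt a+n}}{y^{2n+2}}Y(a,y)b .\]
Its product $*_n$ satisfies $o(a*_nb)=o(a)o(b)$ in degrees $\le n$ of any $\N$--graded module. Each of its simple modules is $X(j)$ for an irreducible $\N$--graded module $X$ and some $j\le n$.

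Choose $n\ge0$ with $\operatorname{Re}(\Delta(x+\nu)-\Delta(x))>-n$ for all $\nu\in L$, where $x$ is as in Lemma \ref{tame}. Let $\psi=\psi_{u',u_0}$ with $u'\in N(0)^*$. Then $\psi$ kills the image of $L(-1)+L(0)$. So for homogeneous $a,b\in U_t$, skew symmetry gives
\[ \psi[a;b](z)=z^{-\wt a-\wt b}\,\psi[b;a](1/z).\]
These functions are $\sigma$--invariant, hence rational. By \eqref{bound}, $\psi[a;b]$ is $O(z^{-\wt a-n})$ at $0$ and $O(z^{-\wt a+n})$ at $\infty$. The residue theorem gives $\psi(a\circ_nb)=0$.

Thus $o(c)u_0=0$ for all $c\in O_n\cap\M$. This space is an ideal for $*_n$, and $u_0$ generates $N(0)$. So $N(0)$ is a simple module for the weight zero part $A^T$ of $A=A_n(U_t)$. The cyclic module $A\otimes_{A^T}N(0)$ has weight zero part $N(0)$, so it is nonzero. Any of its simple quotients contains $N(0)$.
\end{proof}

\section{The classification of irreducible modules and Zhu's algebra}\label{s6}

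Fix $t\in T$ and let $H$ be the identity component of $G_t$. Its root system is $\Phi_t$, and $U=U_t$ is the fixed point algebra of its center $Z(H)$. In particular, $U$ is simple. Let $K$ be the simply connected cover of $H/Z(H)$, and $W_t$ its Weyl group. Then $K$ acts on $U$, with $U^K=V^H$ and with zero weight space $\M$. Choose a positive system in $\Phi_t$. From now on $E_\lambda$ denotes an irreducible $K$--module.

Let $X$ be an irreducible $\N$--graded $U$--module. By Theorem \ref{finite}(ii) it has finitely many $K$--conjugates. Since $K$ has no proper subgroups of finite index, they are all isomorphic to $X$. So $K$ acts on the quotient $\operatorname{End}X(0)$ of $A(U)$. As $K$ is semisimple and simply connected, this lifts uniquely to an action on $X(0)$, which extends to $X$ by the functoriality of Zhu's construction. By Lemma \ref{tools}(iii),
\[ X=\bigoplus_\lambda E_\lambda\otimes X^\lambda=\bigoplus_\mu X_\mu .\]
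The nonzero $X^\lambda$ are irreducible and pairwise non-isomorphic over $V^H$. The same is true of the weight spaces $X_\mu$ over $\M$.

All weights of $X$ lie in one coset of $\Z\Phi_t$. \emph{Every dominant $\lambda$ in this coset has $X^\lambda\ne0$.} Indeed, $V$ contains every irreducible $G$--module, so $U$ contains every irreducible $H/Z(H)$--module $E$. If $E_\lambda$ occurs in $X$, then so does every constituent of $E\otimes E_\lambda$, by Lemma \ref{tools}(ii).

Now let $t_x=t$. Let $X[x]$ be an irreducible quotient of the $U$--submodule of $\bigoplus_{\nu\in\Z\Phi_t}F_{x+\nu}$ generated by $v_x$. It is completely reducible and multiplicity free over $\M$. So the image of $v_x$ generates a weight space
\[ X[x]_{\mu(x)}\cong\LL(x),\]
and $X[x]_{\mu(x)+\nu}$ is a subquotient of $F_{x+\nu}$. By Lemma \ref{tools}(iv), $X[x]$ is the only irreducible $U$--module containing $\LL(x)$. So $X[x]$ and the weight $\mu(x)$ depend only on the isomorphism class of $\LL(x)$. By \eqref{weyl},
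\begin{equation}\label{mu}
X[wx]\cong X[x],\qquad\mu(wx)=w\mu(x)\qquad(w\in W_t).
\end{equation}

\begin{proposition}\label{structure}
Let $X$ be an irreducible $\N$--graded $U$--module, and suppose that some nonzero weight space of $X$ has monodromy $t$. Then for every $\lambda$ with $X^\lambda\neq0$ there is $x$ with $t_x=t$ such that $X\cong X[x]$, $\mu(x)=\lambda$, and the top level of $X^\lambda$ is the character $\psi_x$. In particular, every nonzero weight space of $X$ is isomorphic to some $\LL(x)$.
\end{proposition}

\begin{proof}
Suppose first that $E_\lambda\otimes X^\lambda$ meets a weight space with monodromy $t$. An eigenvector of $A(\W)$ in the top level of $X^\lambda$ then gives a diagonal coefficient to which Proposition \ref{compare} applies. It agrees on $V^{G_t}$ with some $\psi_x$, where $t_x=t$.

Apply Lemma \ref{tools}(iv) to $V^H$ and the finite group $G_t/H$. We find that $X^\lambda$ is conjugate to the irreducible $V^H$--module with one-dimensional top level $\psi_x$. Every component of $G_t$ meets the normalizer of $T$. So by \eqref{weyl} we may change $x$, keeping $t_x=t$, so that the top level of $X^\lambda$ is $\psi_x$.

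Now Lemma \ref{tools}(iv), applied to $U$ and $K$, gives $X\cong X[x]$. The top level of $X_{\mu(x)}$ generates a $V^H$--module isomorphic to $X^\lambda$, so it lies in $E_\lambda\otimes X^\lambda$. By \eqref{mu} we may assume that $\mu(x)$ is dominant. Denote this weight by $\lambda'$. Then $\lambda'\le\lambda$.

By hypothesis this argument applies to at least one $\lambda$. Then all weight spaces of $X$ are subquotients of the $F_{x+\nu}$, and so they have monodromy $t$. Hence the argument applies to every $\lambda$.

We have obtained a map $\lambda\mapsto\lambda'\le\lambda$ from the set of all dominant weights of a coset to itself. It is injective, because the one-dimensional top level of $X_{\lambda'}$ lies in only one isotypic component. Induction on the dominance order gives $\lambda'=\lambda$. The last assertion follows from \eqref{mu}.
\end{proof}

It remains to compare the modules $\LL(x)$ with each other.

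\begin{lemma}\label{exponent}
If $\LL(x)\cong\LL(x')$, $\nu\in P$ and $c_\nu(x)\ne0$, then $(x-x',\nu)\in\N$.
\end{lemma}

\begin{proof}
The series $Y(a(\nu),y)a(-\nu)$ has coefficients in $\M$, where $\psi_x$ and $\psi_{x'}$ agree. Compare the two expansions \eqref{lead}. By Proposition \ref{product}, the one for $x$ has nonzero leading coefficient.
\end{proof}

Let $t_x=t$, so that $\Phi_t=\{\alpha:(x,\alpha)\in\Z\}$. Call an element of $\h$ \emph{dominant} if it pairs with every positive root of $\Phi_t$ to a nonnegative integer. Only roots in $\Phi_t$ can give vanishing factors of $c_\nu(x)$. Hence
\begin{equation}\label{dom}
c_\nu(x)\ne0\quad\text{if $x$ and $\nu\in P$ are dominant.}
\end{equation}

\begin{lemma}\label{weights}
Let $t_x=t$ and $\alpha\in\Phi_t$, and put $n=\la\mu(x),\alpha^\vee\ra$.
\begin{enumerate}
\item[(i)] If $(x,\alpha)\ge0$, then $0\le n\le(x,\alpha)/p_\alpha$.
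\item[(ii)] If $x$ is dominant and $\alpha$ is simple in $\Phi_t$, then $n=0$ if and only if $(x,\alpha)<p_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weight space of $X[x]$ of weight $s_\alpha\mu(x)=\mu(x)-n\alpha$ has lowest conformal weight $\Delta(x)$, and it is a subquotient of $F_{x-n\alpha}$. So
\[ 0\le\Delta(x)-\Delta(x-n\alpha)=n(x,\alpha)-n^2p_\alpha .\]
This proves (i) and one direction of (ii).

Suppose that $n=0$ and $(x,\alpha)\ge p_\alpha$. By \eqref{mu}, $\LL(s_\alpha x)\cong\LL(x)$. Choose $\nu\in P$ with $(\nu,\alpha^\vee)=-1$. Add to it a large element of $P$ which is orthogonal to $\alpha$ and positive on the other simple roots of $\Phi_t$. Then $\nu$ is positive on all positive roots of $\Phi_t$ except $\alpha$. The only factors of $c_\nu(x)$ that could vanish are $j-(x,\alpha)$ with $0<j<p_\alpha$, so $c_\nu(x)\ne0$. But $(x-s_\alpha x,\nu)=-(x,\alpha)<0$, contrary to Lemma \ref{exponent}.
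\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Every irreducible $\N$--graded $\M$--module is isomorphic to $\LL(x)$ for some $x\in\h$. In particular, it is a subquotient of a Fock module, and its top level is one-dimensional. Moreover, $\LL(x)\cong\LL(x')$ if and only if $x\sim x'$ in the sense of \eqref{equiv}.
\end{theorem}

\begin{proof}
Let $N$ be irreducible. It has a monodromy $t$ by Proposition \ref{monodromy}. Take $X$ as in Proposition \ref{lift}. Then $N(0)$ embeds in some weight space $X_\mu$, so $N$ and $X_\mu$ share a diagonal coefficient. By Lemma \ref{tools}(iv) for the trivial group, $N\cong X_\mu$. Proposition \ref{structure} gives the first assertion.

If $(x,\alpha)\in\{1,\dots,p_\alpha-1\}$, then $s_\alpha$ fixes $\mu(x)$ by Lemma \ref{weights}(i). So $\LL(s_\alpha x)\cong\LL(x)$ by \eqref{mu}.

Conversely, let $\LL(x)\cong\LL(x')$. Then $t_x=t_{x'}=t$ and $\mu(x)=\mu(x')$. Choose the positive system of $\Phi_t$ so that $x$ is dominant, and choose $w\in W_t$ so that $w^{-1}x'$ is dominant. By Lemma \ref{weights}(i), both $\mu(x)$ and $w^{-1}\mu(x)$ are dominant. So $w$ fixes $\mu(x)$, and $\LL(w^{-1}x')\cong\LL(x)$.

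Apply Lemma \ref{exponent} and \eqref{dom} in both directions. We find that $x-w^{-1}x'$ is orthogonal to all dominant $\nu\in P$. These span $\h$, so $x'=wx$. By Lemma \ref{weights}(ii), $w$ is a product of simple reflections $s_\beta$ of $W_t$ with $0\le(x,\beta)<p_\beta$. For such $\beta$ and any $w'\in W$ we have $w's_\beta x=s_{w'\beta}(w'x)\sim w'x$. Hence $wx\sim x$.
\end{proof}

Let $\mathcal Q$ be the algebra of polynomials on $\h$ which are constant on the classes of $\sim$. It is the difference version of the algebra of quasi-invariants (cf.\ \cite{CV}), with multiplicities $p_\alpha-1$.

\begin{theorem}\label{zhu}
Zhu's algebra $A(\M)$ is a finite module over $A(\W)\cong\C[\h]^W$. The homomorphism
\[ \Psi:A(\M)\to\C[\h],\qquad\Psi([a])(x)=\psi_x(a),\]
is $W$--equivariant and has nilpotent kernel. Its image $\mathcal A$ satisfies $\C[\h]^W\subset\mathcal A\subset\mathcal Q$. The normalization of $\mathcal A$ is $\C[\h]$, and $\Spec\mathcal Q\to\Spec\mathcal A$ is bijective.
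\end{theorem}

\begin{proof}
Finiteness is Theorem \ref{finite}, and equivariance is \eqref{weyl}. By Theorem \ref{main}, $\Ker\Psi$ is the Jacobson radical. It is nil because $A(\M)$ has countable dimension, and hence nilpotent because $A(\M)$ is Noetherian. The map $\h\to\Spec\mathcal A$ is finite and surjective, and its fibres are the classes of $\sim$. A generic class is a single point. The remaining assertions follow.
\end{proof}

\begin{remark}
For $\ell=1$ and $s=(x,\alpha)$, the algebra $\mathcal Q$ is generated by $s^2$ and $s\prod_{j=1}^{p-1}(s^2-j^2)$. It is the coordinate ring of the curve of \cite{A}, where it is shown that $\Psi$ is an isomorphism onto $\mathcal Q$. The parametrization of this curve is called injective in \cite{A}; in fact the curve has $p-1$ nodes, which does not affect the theorems there. In higher rank we have not decided whether $\Ker\Psi=0$, or whether $\mathcal A=\mathcal Q$. Neither question affects the irreducible modules.
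\end{remark}

We finish with the algebra $V$. Call $r\in L^*$ \emph{restricted} if $0\le(r,\alpha_i)<p_i$ for all $i$. Let $\LL_\W(x)$ be the irreducible $\W$--module with top level $\psi_x$.

\begin{theorem}\label{triplet}
The vertex operator algebra $V$ is irrational, and it has exactly $|L^*/L|=p_1\cdots p_\ell\,|P/L|$ irreducible $\N$--graded modules. They are indexed by a restricted $r$ and a coset $C\in P/L$. As modules for $\g$ and $\W$ they are
\[ X_{r,C}\cong\bigoplus_{\lambda\in C\ \mathrm{dominant}}E_\lambda\otimes\LL_\W(r+\lambda).\]
Each of them is a subquotient of an irreducible $V_L$--module.
\end{theorem}

\begin{proof}
Take $t=1$, so that $U=V$. The correlation functions of a $V$--module are rational, so its weight spaces have monodromy $1$. By Proposition \ref{structure} and \eqref{mu}, every irreducible module is $X[x]$ for a dominant $x\in L^*$. Write uniquely $x=r+\lambda$ with $r$ restricted and $\lambda\in P$ dominant.

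Let $\nu\in L$ be dominant. By Proposition \ref{product} and \eqref{dom}, $v_x$ and $v_{x+\nu}$ generate the same $V$--module. So $X[x+\nu]\cong X[x]$ and $\mu(x+\nu)=\mu(x)+\nu$. Therefore $X_{r,C}=X[r+\lambda]$ and $\epsilon=\mu(r+\lambda)-\lambda$ depend only on $r$ and $C=\lambda+L$.

For each $i$ we can choose a dominant $\lambda\in C$ with $(\lambda,\alpha_i^\vee)\in\{0,1\}$. Lemma \ref{weights} then gives $(\epsilon,\alpha_i^\vee)=0$. So $\mu(r+\lambda)=\lambda$, and the decomposition follows from Proposition \ref{structure}. The module $\LL_\W(r+\lambda)$ determines the dominant element $r+\lambda$. Hence the $X_{r,C}$ are pairwise non-isomorphic.

Suppose that $V$ were rational. Then $\bigoplus_{\nu\in L}F_{-x_0+\nu}$ would be completely reducible over $\M$, and $v_{-x_0}$ would generate $\LL(-x_0)$. The vacuum functional $\psi_{x_0}$ is $W$--invariant and $-x_0\in Wx_0$, so $\LL(-x_0)\cong\M$ by \eqref{weyl}. But $L(-1)v_{-x_0}=2x_0(-1)v_{-x_0}\ne0$, whereas $L(-1)\one=0$.
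\end{proof}

\end{document}
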